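# Smooth rigidity off a finite set for actions of SL(n,ℤ) on n-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and $r>1$. We prove that every $C^r$ action on $\mathbb T^n$ of a finite-index subgroup of $\mathrm{SL}(n,\mathbb Z)$ with standard homotopy data is $C^r$ conjugate, on an invariant open set, to an affine action on the complement of a finite set. We assume no analyticity, invariant measure, lifting or hyperbolicity. More generally, on any closed $n$-manifold, a measurable conjugacy to the linear action is a $C^r$ diffeomorphism off a finite set. Combined with a theorem of Brown and Lee, this gives a smooth model for every positive-entropy ergodic measure of a smooth action of a lattice in $\mathrm{SL}(n,\mathbb R)$ on an $n$-manifold.

## 1. Introduction

Throughout, $n\ge3$, $E=\mathbb R^n$ and $X=\mathbb T^n=E/\mathbb Z^n$. The letter $L$ denotes either $X$ or the infratorus $X/\pm I$. We write $q:E\to L$ for the projection and $\lambda$ for Haar probability on $X$ or $L$. An action of $\Gamma<\mathrm{SL}(n,\mathbb Z)$ on $\mathbb T^n$ has *standard homotopy data* if each $\gamma$ acts on $\pi_1(\mathbb T^n)$ by the matrix $\gamma$.

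### Previous results

Katok and Rodriguez Hertz [KRH10] considered real-analytic actions of finite-index subgroups of $\mathrm{SL}(n,\mathbb Z)$ with standard homotopy data. They assumed an ergodic invariant measure whose support lies in no ball. They proved that a finite-index subgroup is analytically conjugate, on an open set, to the linear action off a finite set. They asked whether this holds for differentiable actions, and whether the whole group is semiconjugate to an affine action. Fisher and Whyte [FW] had also asked about regularity off a finite set.

The strongest later results known to me are these.

* **Analytic actions.** Rodriguez Hertz and Wang [RHW1] classified real-analytic actions of lattices in $\mathrm{SL}(n,\mathbb R)$ on closed $n$-manifolds, in the framework of a conjecture of Fisher and Melnick [FM]; see also [RHW2]. Their proof rests on superrigidity for cocycles of analytic germs.
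* **Smooth actions with uniform hyperbolicity.** Brown, Rodriguez Hertz and Wang [BRHW] obtained a smooth conjugacy for actions that lift to the universal cover and have an Anosov element. Lee [Le] obtained one from an invariant volume and a dominated splitting.
* **Smooth actions in general.** For actions that lift, [BRHW] gives a Hölder semiconjugacy and an absolutely continuous invariant measure. For positive-entropy measures on arbitrary $n$-manifolds, Brown and Lee [BL] obtained a measurable conjugacy to an affine action. For maximal rank abelian actions, [KRH16] gives smoothness along stable manifolds and in Whitney's sense on sets of large measure.

None of these gives a differentiable conjugacy on an open set for a non-analytic action without a uniform dynamical hypothesis.

### New results

Let $r\in(1,\infty]\cup\{\omega\}$. Non-integer values of $r$ denote Hölder classes.

**Theorem A.** *Let $\Gamma<\mathrm{SL}(n,\mathbb Z)$ have finite index, and let $\alpha$ be a $C^r$ action of $\Gamma$ on $\mathbb T^n$ with standard homotopy data. There are an affine action $\rho$ of $\Gamma$ on $X$ with standard linear part, a finite $\rho$-invariant set $F$, and a continuous map $h:\mathbb T^n\to X$ homotopic to the identity, such that:*

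1. *$h\circ\alpha(\gamma)=\rho(\gamma)\circ h$ for every $\gamma\in\Gamma$;*
2. *$h$ restricts to a $C^r$ diffeomorphism $h^{-1}(X\setminus F)\to X\setminus F$;*
3. *the fibers of $h$ over $F$ are connected.*

In particular $\alpha$ preserves a probability measure with positive $C^{r-1}$ density on $h^{-1}(X\setminus F)$. The conjugacy loses no regularity. The set $F$ cannot be dispensed with, since one can insert disks along a finite orbit [FM].

The main step holds on any manifold.

**Theorem B.** *Let $\Gamma<\mathrm{SL}(n,\mathbb Z)$ have finite index, and let $\alpha$ be a $C^r$ action of $\Gamma$ on a closed $n$-manifold $M$ preserving a probability $\mu$. Let $h_0:(M,\mu)\to(L,\lambda)$ be a measurable isomorphism between $\alpha$ and the linear action. Then there is a finite invariant set $F\subset L$, containing the singular points of $L$, such that $h_0^{-1}$ agrees almost everywhere with an equivariant $C^r$ diffeomorphism from $L\setminus F$ onto an open subset of $M$.*

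**Theorem C.** *Let $\alpha$ be a $C^\infty$ action of a lattice $\Gamma<\mathrm{SL}(n,\mathbb R)$ on a closed connected $n$-manifold. Let $\mu$ be an ergodic invariant probability for which some element has positive entropy. Then there are a finite-index subgroup $\Gamma'$ and disjoint $\Gamma'$-invariant open sets $U_1,\dots,U_m$ of total measure one with the following property. The action of $\Gamma'$ on $U_i$ is $C^\infty$ conjugate to a linear action on the complement of a finite set in a torus or infratorus, and the conjugacy takes $\mu|_{U_i}$ to a multiple of $\lambda$.*

If $\mu$ is a volume, then $\bigcup U_i$ is open and dense. So Theorem C proves the "essentially algebraic" picture of Zimmer and Katok–Lewis, as formulated in [KRH10, §1], for smooth actions in dimension $n$ with an ergodic volume of positive entropy. For $n\ge4$, a measure as in Theorem C exists whenever some element has positive topological entropy [BL, Corollary 1.3].

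The preprint [BL] is used only for Theorem C. The case $r=\omega$ is included for completeness and is not claimed as new. Unlike the analytic classification [RHW1], our results do not describe the action outside the open sets.

### Method

An abelian subgroup shows that the measurable conjugacy has a derivative $\sigma$ almost everywhere (§3). A random walk on $\Gamma$ shows that, off a finite set, the conjugacy is continuous and $\sigma$ has locally bounded distortion (§4). This uses drift functions in the style of Eskin–Margulis and Benoist–Quint, and expansion on average in the style of Dolgopyat–Krikorian. A maximum principle then gives one derivative after another (§5). It replaces the local linearization theorem used in [KRH10].

## 2. Quoted results

A *Cartan subgroup* of $\mathrm{SL}(n,\mathbb Z)$ is a subgroup $C\cong\mathbb Z^{n-1}$ consisting of units of a totally real field of degree $n$, acting on a lattice in that field. By Dirichlet's unit theorem, every finite-index subgroup contains one. It is diagonalizable over $\mathbb R$, and its finite-index subgroups preserve no nontrivial proper subtorus. For each eigenline, some element expands that line and contracts all the others.

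**(Q1)** [KKRH], [KRH16, Theorems 1 and 2]. Let $\mathbb Z^{n-1}$ act by $C^r$ diffeomorphisms on a closed $n$-manifold. Let $\mu$ be an ergodic measure whose Lyapunov functionals are in general position and for which some element has positive entropy. Then $\mu$ is absolutely continuous. On an invariant set of positive measure, a finite-index subgroup is measurably isomorphic, by a map $h_1$, to an affine Cartan action on a torus or infratorus $L_1$. The map $h_1$ sends almost every stable manifold of each element $C^1$-diffeomorphically onto a stable leaf of the model. It extends to a continuous map $O\to L_1$ on an open set $O$.

**(Q2)** [EL, Theorem 1.1]. Let $\mathbb Z^d$, $d\ge2$, act by automorphisms of a torus, with no virtually cyclic factors. Every ergodic invariant measure is a finite average of measures ergodic under a finite-index subgroup $\Lambda$. Each of these is invariant under translation by a closed $\Lambda$-invariant subgroup $K$, and every element of $\Lambda$ has zero entropy on the quotient by $K$.

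Now let $\Gamma<\mathrm{SL}(n,\mathbb Z)$ have finite index. Let $\nu$ be the uniform measure on a finite symmetric generating set containing the identity, and let $g_N$ be a random element with law $\nu^{*N}$. "Stationary measure" means a $\nu$-stationary probability.

**(Q3)** [BFLM]. If $x\in X$ is not rational, then $\nu^{*N}*\delta_x\to\lambda$. Hence an ergodic stationary measure on $X$ is either $\lambda$ or the uniform measure on a finite orbit.

**(Q4)** [Fu]. Let $V$ be $E$ or the adjoint representation $\mathfrak{sl}_n$. For every stationary measure on $\mathbb P(V)$, the integral of $\mathbb E\log(|g_1w|/|w|)$ equals the top Lyapunov exponent, which is positive.

We also use the following elementary fact.

**(Q5)** The uniform measures on a sequence of distinct finite orbits converge to $\lambda$.

Indeed, $\mathrm{SL}(n,\mathbb Z)$ is transitive on the points of exact order $k$, and there are at least $k^n/\zeta(n)$ of them. So any limit measure is invariant and is bounded by $\zeta(n)[\mathrm{SL}(n,\mathbb Z):\Gamma]\,\lambda$. By ergodicity it equals $\lambda$.

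Fix a smooth Riemannian metric on $M$. Norms and absolute determinants refer to it.

## 3. Regularity almost everywhere

In this section $C$ is a Cartan subgroup, and we use coordinates on $E$ in which $C$ is diagonal. The use of cubes bounded by stable leaves comes from [KRH07, KRH16].

**Proposition 3.1.** *Let $C$ act by $C^r$ diffeomorphisms on a closed $n$-manifold $M$, with an ergodic invariant probability $\mu$. Let $h_0:(M,\mu)\to(L,\lambda)$ be an equivariant measure-preserving map. There is a measurable map $\Phi:E\to M$, with $\Phi_*\mathrm{Leb}\ll\mu$ and $h_0\circ\Phi=q$ almost everywhere, such that:*

1. *For each $i$ and almost every $c$, the restriction of $\Phi$ to $\{y_i=c\}$ is a $C^1$ immersion. We call these hyperplanes good.*
2. *At almost every point $\Phi$ has an invertible approximate derivative, whose columns are the partial derivatives.*
3. *For almost every $x$ there is a sequence $t\to0$ such that the faces of $Q_t=x+[-t,t]^n$ lie in good hyperplanes, and $\Phi$ maps all of $\partial Q_t$ and almost all of $Q_t$ into an $O(t)$-neighborhood of $\Phi(x)$.*

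*Proof.* **Construction of $\Phi$.** Let $\chi_1,\dots,\chi_n$ be the Lyapunov functionals of $\mu$. Ruelle's inequality and the entropy of the factor $L$ give $\sum_i\max(\chi_i(a),0)\ge c|a|$ for some $c>0$. This holds on $C$ and hence on $C\otimes\mathbb R$. If $n-1$ of the functionals vanished at some $a\ne0$, it would fail for $a$ or for $-a$. So the functionals are in general position and (Q1) applies.

Pass to a finite-index subgroup and choose the origin so that the model on $L_1$ comes from a linear action on a torus $X_1$. Let $q_1:E\to L_1$ be the projection, and put $f=h_0\circ h_1^{-1}:L_1\to L$. By ergodicity, $f$ takes Haar measure to Haar measure.

Let $R\subset X_1\times X$ be the preimage of the graph of $f$. Its fibers over $X_1$ have at most two points, and it carries an ergodic joining of the two Haar measures. Apply (Q2) to this joining. We get a joining $J$ for a finite-index subgroup, carried by $R$ and invariant under a closed subgroup $K$.

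The identity component $K^0$ projects onto both tori. Otherwise one projection of $K$ would be finite, by irreducibility, and the quotient by $K$ would have positive entropy. Also $K\cap(\{0\}\times X)$ is finite, because $R$ has finite fibers. So $K^0$ is an $n$-dimensional subtorus covering both factors.

As $J$ is an average of Haar measures on cosets of $K^0$, some coset is contained in $R$ up to a null set. Lifting that coset gives an affine isomorphism $A:E\to E$ with $f\circ q_1\circ A=q$ almost everywhere. The linear part of $A$ intertwines the two linear actions. Set $\Phi=h_1^{-1}\circ q_1\circ A$.

**Proof of (1).** The coordinate hyperplanes are stable leaves, and the conditional measures of $\mu$ on stable manifolds are equivalent to leaf volume. So by (Q1), for almost every $c$, the map $\Phi$ agrees almost everywhere on $\{y_i=c\}$ with a $C^1$ immersion $\Phi_{i,c}$.

By Lusin's theorem, almost all of $\mathbb R$ is covered by an increasing sequence of compact sets $P$ on which all the maps $c\mapsto\Phi_{i,c}$ are continuous in the $C^1_{\rm loc}$ topology. We may assume that each $P$ is the support of $\mathrm{Leb}|_P$. By Fubini's theorem and continuity, the maps $\Phi_{i,c}$ with $c\in P$ agree wherever their domains meet. We may therefore change $\Phi$ on a null set so that it equals all of them. This proves (1).

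After discarding a null set of hyperplanes, continuity also gives
$$h_1(\Phi(y))=q_1(Ay)\quad\text{whenever $y$ lies in a good hyperplane and }\Phi(y)\in O. \tag{3.1}$$

**Proof of (2).** By (1), the partial derivatives exist almost everywhere. By [Fe, 3.1.4 and 3.1.8], $\Phi$ is approximately differentiable almost everywhere, and it is Lipschitz on each of countably many sets that cover almost all of $E$. Since $\Phi_*\mathrm{Leb}$ is absolutely continuous, the area formula shows that the derivative is invertible almost everywhere.

**Proof of (3).** Almost every $x$ has the following properties:

* its coordinates are density points of one of the sets $P$;
* (2) holds at $x$, with derivative $D$;
* $\Phi(x)\in O$;
* $q_1\circ A$ is injective near $x$.

Choose $t\to0$ so that all $x_i\pm t$ lie in $P$ and define good hyperplanes. Work in a chart at $\Phi(x)$. We can reach a point of a face of $Q_t$ by moving from $x$ along a coordinate axis and then within the face. The $C^1$ continuity on $P$ therefore gives
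$$\Phi(y)=\Phi(x)+D(y-x)+o(t)\qquad\text{uniformly for }y\in\partial Q_t .$$
So $\Phi|_{\partial Q_t}$ has nonzero winding number about $\Phi(x)$. Let $\Omega_t$ be the component of $M\setminus\Phi(\partial Q_t)$ containing $\Phi(x)$. It has diameter $O(t)$, and it contains a ball about $\Phi(x)$ of radius comparable to $t$.

For small $t$ we have $\Phi(\partial Q_t)\subset O$. By (3.1), no interior point of $Q_t$ lying in a good hyperplane is mapped into $\Phi(\partial Q_t)$. Hence $1_{\Omega_t}\circ\Phi$ is constant on almost every axis-parallel segment in the interior of $Q_t$. It is therefore almost everywhere constant on $Q_t$. Approximate differentiability at $x$ shows that the constant is $1$ for small $t$. ∎

## 4. Continuity and bounded distortion

In §§4–5 we assume the hypotheses of Theorem B. Let $H:X\to M$ be the composition of $X\to L$ with $h_0^{-1}$. Let $Z\subset X\times M$ be the support of $(\mathrm{id},H)_*\lambda$. It is compact and invariant, and all its fibers $Z_x\subset M$ are nonempty.

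Apply Proposition 3.1 to a Cartan subgroup of $\Gamma$, and let $v_0$ be one of its eigenvectors. The map $\Phi$ is the lift of $H$ to $E$, up to a null set. Using equivariance under $\Gamma$, we obtain:

* **(H1)** $Z_x=\{H(x)\}$ for almost every $x$.
* **(H2)** The approximate derivative $\sigma(x):E\to T_{H(x)}M$ exists and is invertible almost everywhere, and $\sigma(\gamma x)=D\alpha(\gamma)\,\sigma(x)\,\gamma^{-1}$.
* **(H3)** For $v\in\Gamma v_0$, on almost every line parallel to $v$, the map $H$ agrees almost everywhere with a $C^1$ immersion whose derivative is $\sigma v$ almost everywhere.

For an additive cocycle $c$ and a stationary measure $m$, put $I(c,m)=\int\mathbb E\,c(g_1,y)\,dm(y)$. We use the following observation several times. If $c(\gamma,y)=\psi(\gamma y)-\psi(y)$ with $\psi$ measurable, and $c(\gamma,\cdot)$ is bounded for each $\gamma$, then $I(c,m)=0$. To see this, truncate $\psi$ and use dominated convergence.

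**Lemma 4.1 (drift).** *Let $Y$ be a compact metrizable $\Gamma$-space, $\pi:Y\to X$ a continuous equivariant map, and $c:\Gamma\times Y\to\mathbb R$ a continuous cocycle. Suppose $I(c,m)>0$ for every stationary $m$ with $\pi_*m=\lambda$. Then there are a nonempty finite invariant set $F\subset X$, a number $A>0$ and an integer $N$ such that, with $\phi=\log d(\cdot,F)$,*
$$\mathbb E\big[c(g_N,y)+A\phi(g_N\pi y)-A\phi(\pi y)\big]\ge2\qquad\text{for all }y\notin\pi^{-1}F .$$

*Proof.* We first find $F$ and $\kappa>0$ such that $I(c,m)\ge\kappa$ for every ergodic stationary $m$ not carried by $\pi^{-1}F$. Suppose there are none. Let $F_j$ be the set of $j!$-torsion points, and choose ergodic $m_j$ not carried by $\pi^{-1}F_j$ with $I(c,m_j)<1/j$. By (Q3) and (Q5), $\pi_*m_j\to\lambda$. A limit point of $(m_j)$ then contradicts the hypothesis.

Let $\hat X$ be the blow-up of $X$ in which each point of $F$ is replaced by $\mathbb P(E)$. The cocycle $b(\gamma,x)=\phi(\gamma x)-\phi(x)$ extends continuously to $\hat X$. On the added projective spaces it equals $\log(|\gamma v|/|v|)$. Consider $\hat c=c+Ab$ on the compact space $\hat Y=Y\times_X\hat X$, and let $m$ be an ergodic stationary measure on $\hat Y$.

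* If $m$ lies over $X\setminus F$, then $I(b,m)=0$, so $I(\hat c,m)\ge\kappa$.
* If $m$ lies over $F$, then $I(b,m)$ is the positive constant from (Q4). So $I(\hat c,m)\ge\kappa$ once $A$ is large, independently of $m$.

Thus $I(\hat c,m)\ge\kappa$ for all stationary $m$ on $\hat Y$. Suppose that for every $N$ some $y_N\in\hat Y$ had $\mathbb E\,\hat c(g_N,y_N)<2$. A limit point of $\frac1N\sum_{j<N}\nu^{*j}*\delta_{y_N}$ would be a stationary measure with $I(\hat c,m)\le0$, a contradiction. ∎

**Proposition 4.2.** *The fiber $Z_x$ is a single point for all $x$ outside a finite invariant set. Thus $H$ has a continuous equivariant version off that set.*

*Proof.* Let $Y=\{(x,p,[\xi]):(x,p)\in Z,\ [\xi]\in\mathbb P(T_pM)\}$, with the cocycle $c=\log(|D\alpha(\gamma)\xi|/|\xi|)$. Let $m$ be a stationary measure over $\lambda$. By (H1) we can write $\xi=\sigma(x)v$ at $m$-almost every point. By (H2), the distribution of $[v]$ is stationary, and $c$ differs from $\log(|\gamma v|/|v|)$ by a measurable coboundary. So $I(c,m)>0$ by (Q4). Let $F,A,N$ be given by Lemma 4.1.

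On triples $z=(x,p,p')$ with $x\notin F$ and distinct $p,p'\in Z_x$, define
$$f(z)=\log d(p,p')+A\phi(x).$$
This function is bounded above, and $f(\gamma z)-f(z)$ is bounded for each $\gamma$. As $d(p,p')\to0$, the increment of $\log d(p,p')$ equals $c(\gamma,(x,p,[\exp_p^{-1}p']))+o(1)$, uniformly for $\gamma\in\operatorname{supp}\nu^{*N}$. So there are $\delta,C_0>0$ with
$$\mathbb E f(g_Nz)-f(z)\ge1-C_0\,1_{D}(x),\qquad D=\{x:\operatorname{diam}Z_x\ge\delta\}.$$
The set $D$ is closed, and $\lambda(D)=0$ by (H1).

Suppose that $x\notin F$ and that $Z_x$ contains two points. Iterating the inequality and using the upper bound on $f$, we get
$$\liminf_{k\to\infty}\frac1k\sum_{j<k}(\nu^{*jN}*\delta_x)(D)\ge\frac1{C_0}.$$
By (Q3), $x$ is rational. The uniform measure on its orbit then gives $D$ mass at least $1/C_0$. By (Q5), only finitely many orbits do so.

Continuity of $H$ off these orbits and $F$ follows because $Z$ is compact. ∎

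For an invertible linear map $T:E\to T_pM$, put $\bar T=|\det T|^{-1/n}T$.

**Proposition 4.3.** *There is a finite invariant set off which $\bar\sigma$ and $\bar\sigma^{-1}$ are locally essentially bounded.*

*Proof.* Consider the compact bundle over $Z$ with fiber $\mathbb P\operatorname{Hom}(E,T_pM)$. The group acts on it by $\gamma\cdot T=D_p\alpha(\gamma)\,T\gamma^{-1}$. Define a continuous cocycle
$$c(\gamma,[T])=n\log\frac{\|\gamma\cdot T\|}{\|T\|}-\log|\det D_p\alpha(\gamma)| .$$
On invertible maps it is the coboundary of $f_0(T)=n\log\|\bar T\|$. Let $Y$ be the closed invariant subset consisting of the *singular* maps.

Let $m$ be a stationary measure on $Y$ over $\lambda$. By (H1), we can write $T=\sigma(x)B$ at $m$-almost every point. By (H2), $\gamma$ acts on $B$ by conjugation. Since $B$ is singular and nonzero, it is not scalar, so its traceless part $B_0$ is nonzero. The difference between $c$ and $n\log(|\gamma B_0\gamma^{-1}|/|B_0|)$ is the coboundary of
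$$n\log(\|T\|/|B_0|)-\log|\det\sigma(x)| .$$
So $I(c,m)>0$, by (Q4) for $\mathfrak{sl}_n$.

Let $F,A,N$ be given by Lemma 4.1, and put $f(x)=f_0(\sigma(x))+A\phi(x)$. The function $\phi$ is bounded above. So if $f(x)$ is large, then $[\sigma(x)]$ is close to a singular map in the same fiber. By uniform continuity of $c$, there is $R$ such that
$$\mathbb E f(g_Nx)-f(x)\ge1\qquad\text{for almost every $x$ with }f(x)>R.$$
The increments $f(g_Nx)-f(x)$ are bounded by a constant $C_0$. For small $\varepsilon>0$ and such $x$, it follows that
$$\mathbb E\,e^{-\varepsilon(f(g_Nx)-f(x))}\le1-\varepsilon+\varepsilon^2C_0^2<1 .$$
Hence the bounded function $u=\min(e^{-\varepsilon f},e^{-\varepsilon R})$ satisfies $\mathbb E\,u(g_Nx)\le u(x)$ almost everywhere, with strict inequality where $f>R$. The two sides have the same integral, because $\lambda$ is invariant. So $f\le R$ almost everywhere, that is,
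$$\|\bar\sigma(x)\|^n\le e^R\,d(x,F)^{-A}.$$
Since $|\det\bar\sigma|=1$, this also bounds $\bar\sigma^{-1}$. ∎

From now on $F$ is a nonempty finite invariant set containing the exceptional sets of both propositions, and $H$ is continuous on $X\setminus F$.

## 5. Smoothness: proof of Theorem B

### 5.1. A maximum principle

Let $V_k=\mathrm{Sym}^kE^*\otimes E$ be the space of homogeneous polynomial maps $E\to E$ of degree $k$, with the action $(\gamma w)(v)=\gamma\,w(\gamma^{-1}v)$. Let $K_\delta=\{x:d(x,F)\ge\delta\}$. We write $\|\gamma\|\ge1$ for the operator norm of $\gamma$ on $E$.

**Lemma 5.1.** *Let $V$ be $\mathfrak{sl}_n$ or $V_k$ with $k\ge2$. There is a finite set $\mathcal S\subset\Gamma$ such that, for all small $\delta$, all $x\in K_\delta$ and all $w\in V$, some $\gamma\in\mathcal S$ satisfies*
$$\gamma x\in K_\delta\qquad\text{and}\qquad|\gamma w|\ge2\|\gamma\|\,|w| .$$

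*Proof.* In a Cartan subgroup of $\Gamma$, choose $a$ with eigenvalues $a_1\ge\dots\ge a_{n-1}>1>a_n>0$. Since $n\ge3$, we have $a_n^{-1}>a_1$.

The representation $\mathfrak{sl}_n$ is irreducible, and $a$ has spectral radius $a_1/a_n$ on it. The representation $V_k$ has two irreducible summands: the divergence-free maps, and $\mathrm{Sym}^{k-1}E^*$. The spectral radii of $a$ on them are $a_1a_n^{-k}$ and $a_n^{-(k-1)}$. All three numbers exceed $a_1$.

Let $y\in E$ and $w\in V$ be nonzero, and choose a summand in which $w$ has a nonzero component $w'$. Since $\Gamma$ is Zariski dense, there is $s\in\Gamma$ such that both $sy$ and $sw'$ have nonzero components in the respective top eigenspaces of $a$. For large $j$, the element $\gamma=a^js$ satisfies
$$|\gamma y|>|y|,\qquad|\gamma w|>2\|\gamma\|\,|w| .$$
These are open conditions on $([y],[w])\in\mathbb P(E)\times\mathbb P(V)$. By compactness, a finite set $\mathcal S$ serves all pairs.

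Let $\ell=\max_{\gamma\in\mathcal S}\|\gamma^{\pm1}\|$. If $d(x,F)\ge\ell\delta$, then every $\gamma\in\mathcal S$ maps $x$ into $K_\delta$. Otherwise $x=x_0+y$ with $x_0\in F$ and $\delta\le|y|<\ell\delta$. Choose $\gamma$ for the pair $(y,w)$. If $\delta$ is small, then $d(\gamma x,F)=|\gamma y|\ge\delta$. ∎

**Lemma 5.2.** *Let $V,\mathcal S,\ell,\delta$ be as above, let $\eta>0$ and let $0<\theta\le1$. Let $w:K_\delta\times\{v\in E:|v|\le\eta\}\to V$ be bounded. Suppose that*
$$|w(\gamma x,\gamma v)-\gamma w(x,v)|\le C_0|v|^\theta$$
*whenever $\gamma\in\mathcal S$, $x\in K_\delta$, $\gamma x\in K_\delta$ and $|v|\le\eta/\ell$. Then $|w(x,v)|\le C_1|v|^\theta$ for some constant $C_1$.*

*Proof.* For $\varepsilon>0$, let $Q_\varepsilon<\infty$ be the supremum of $|w(x,v)|/(|v|+\varepsilon)^\theta$. Where $|v|\ge\eta/\ell$, this ratio is at most $C_2=(\ell/\eta)^\theta\sup|w|$. Elsewhere, choose $\gamma$ by Lemma 5.1 for $x$ and $w(x,v)$. Then
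$$2\|\gamma\|\,|w(x,v)|\le|w(\gamma x,\gamma v)|+C_0|v|^\theta\le\|\gamma\|\,(Q_\varepsilon+C_0)(|v|+\varepsilon)^\theta .$$
Thus $Q_\varepsilon\le\max\big(C_2,(Q_\varepsilon+C_0)/2\big)$, and so $Q_\varepsilon\le\max(C_2,C_0)$. Let $\varepsilon\to0$. ∎

### 5.2. The first derivative

**Lemma 5.3.** *The projective class $[\sigma]$ agrees almost everywhere with a continuous equivariant field of classes of invertible maps on $X\setminus F$.*

*Proof.* Consider the bundle over $X\setminus F$ with fiber $\mathbb P\operatorname{Hom}(E,T_{H(x)}M)$. Let $W$ be the support of the image of $\lambda$ under the section $[\sigma]$. The set $W$ is invariant. By Proposition 4.3, its fibers consist of classes of invertible maps $T$, with $\bar T^{\pm1}$ bounded over each $K_\delta$.

Let $\Delta<\infty$ be the supremum of the norm of the traceless part of $\bar T^{-1}\bar T'$, over $x\in K_\delta$ and $[T],[T']\in W_x$. Applying $\gamma$ to both maps conjugates $\bar T^{-1}\bar T'$ by $\gamma$. So Lemma 5.1 gives $\Delta\ge2\Delta$, and $\Delta=0$. Hence every $W_x$ is a single point, and $W$ is the graph of a continuous section. ∎

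So $\bar\sigma$ is continuous up to sign. The next lemma recovers the scalar factor of $\sigma$.

**Lemma 5.4.** *The map $H$ is locally $\frac12$-Hölder on $X\setminus F$. If $[\sigma]$ is locally $\theta$-Hölder, with $0<\theta\le1$, then $H$ is locally $C^{1,\theta}$ and $DH$ is everywhere invertible.*

*Proof.* Work on a small ball whose image lies in a chart. Write $\sigma=\psi S$, where $S=\pm\bar\sigma$ is continuous and nearly constant, and $\psi$ is a measurable scalar function.

By (H3), for $v\in\Gamma v_0$, the sign of $\psi$ is essentially constant on almost every segment parallel to $v$. These vectors span $E$, so the sign is essentially constant on the ball. We may assume $\psi>0$. Integrating along such a segment $[y,z]$ gives
$$H(z)-H(y)=a(y,z)\,P(y,z)\,(z-y),\qquad a(y,z)\ge0,\quad P(y,z)\in\operatorname{conv}S([y,z]). \tag{5.1}$$
The group $\Gamma$ acts minimally on $\mathbb P(E)$, so these pairs $(y,z)$ are dense. By continuity, every pair has a representation (5.1). Fix one for each pair.

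Let $\omega$ be a modulus of continuity of $S$. Fix $x$ in a smaller ball. Take $y,z$ with $t/2\le|y-x|\le t$, $|z-x|=t$ and $y-x\perp z-x$. Put $a_1=a(x,y)$, $a_2=a(x,z)$ and $a_3=a(z,y)$. Summing (5.1) around the triangle and applying $S(x)^{-1}$ gives
$$(a_1-a_3)(y-x)-(a_2-a_3)(z-x)=O\big(t\,\omega(t)\max_i a_i\big).$$
By orthogonality, $|a_i-a_j|=O(\omega(t)\max_i a_i)$. For small $t$ this gives $a_1=a_2(1+O(\omega(t)))$. Since $n\ge3$, any two vectors have a common perpendicular. So there is $t_0>0$ such that, uniformly in $x$ and $t\le t_0$,
$$a(x,y)=a(x,y')\big(1+O(\omega(t))\big)\qquad\text{whenever }|y-x|,\,|y'-x|\in[t/2,t]. \tag{5.2}$$

Decrease $t_0$ so that the factor in (5.2) lies in $[2^{-1/2},2^{1/2}]$. At distance $t_0$ the numbers $a(x,y)$ are uniformly bounded. Iterating (5.2) over dyadic scales gives $a(x,y)=O(|y-x|^{-1/2})$. This is the first claim.

If $a(x,y)=0$ for one $y$ with $0<|y-x|\le t_0$, then (5.2) makes $H$ constant near $x$. This contradicts (H2). So these numbers are positive.

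Now suppose $\omega(t)=O(t^\theta)$. The dyadic product of the factors in (5.2) converges. Hence $a(x,y)=a_0(x)(1+O(|y-x|^\theta))$ for a positive bounded function $a_0$. Therefore
$$H(y)=H(x)+a_0(x)S(x)(y-x)+O(|y-x|^{1+\theta})$$
with a uniform constant. So $DH=a_0S$ is invertible. Comparing the expansions at $x$ and $x'$ on a ball of radius $|x-x'|$ shows that $DH$ is $\theta$-Hölder. ∎

Until §5.4 we treat an analytic action as a $C^\infty$ action.

**Proposition 5.5.** *Let $\beta=\min(1,r-1)$. Then $H$ is locally $C^{1,\beta}$ on $X\setminus F$, and $DH$ is invertible.*

*Proof.* For $x\in K_\delta$ and small $v$, let $\Pi$ be parallel transport along the short geodesic from $H(x)$ to $H(x+v)$. By Lemma 5.3, for the appropriate sign the matrix
$$B(x,v)=\pm\,\bar\sigma(x+v)^{-1}\,\Pi\,\bar\sigma(x)$$
is uniformly close to the identity. It has determinant one. Put $w(x,v)=\log B(x,v)\in\mathfrak{sl}_n$.

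We have $\bar\sigma(\gamma x)=\pm\overline{D\alpha(\gamma)}\,\bar\sigma(x)\gamma^{-1}$, and the normalized derivative $\overline{D\alpha(\gamma)}$ is $\beta$-Hölder on $M$. So for $\gamma\in\mathcal S$,
$$B(\gamma x,\gamma v)=\gamma B(x,v)\gamma^{-1}+O\big(d(H(x),H(x+v))^\beta\big).$$
The logarithm commutes with conjugation and is Lipschitz near the identity. So the same relation holds for $w$.

By Lemma 5.4 the error is $O(|v|^{\beta/2})$. Lemma 5.2 gives $w=O(|v|^{\beta/2})$, so $[\sigma]$ is locally $\beta/2$-Hölder. By Lemma 5.4, $H$ is $C^1$. The error is therefore $O(|v|^\beta)$, and a second application of Lemmas 5.2 and 5.4 completes the proof. ∎

### 5.3. Higher derivatives

**Proposition 5.6.** *The map $H$ is $C^r$ on $X\setminus F$.*

*Proof.* For $r<2$ this is Proposition 5.5. Let $k$ be an integer with $2\le k\le r$, and suppose that $H$ is locally $C^{k-1,1}$. Proposition 5.5 gives this for $k=2$. We show that $H$ is $C^k$, and that if $r>k$ it is locally $C^{k,\beta}$ with $\beta=\min(1,r-k)$. The proposition then follows by induction.

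The weak derivative $D^kH$ is locally bounded. Using covariant differentiation along curves in $M$, define $u\in L^\infty_{\rm loc}(X\setminus F,V_k)$ by
$$u(x)(v)=DH(x)^{-1}\,\nabla_t^{\,k-1}\partial_tH(x+tv)\big|_{t=0}.$$
In a chart, $u=DH^{-1}(D^kH+R)$, where $R$ is a smooth function of the $(k-1)$-jet of $H$.

Differentiate the identity $H(\gamma x+t\gamma v)=\alpha(\gamma)H(x+tv)$ a total of $k$ times. On the right side, the only term containing $k$ derivatives of $H$ is $D\alpha(\gamma)\nabla_t^{k-1}\partial_tH$. Since $DH(\gamma x)\gamma=D\alpha(\gamma)DH(x)$, we obtain
$$u(\gamma x)=\gamma u(x)+b_\gamma(x)\qquad\text{almost everywhere}. \tag{5.3}$$
Here $b_\gamma$ is locally a smooth function of the $(k-1)$-jet of $H$ at $x$ and the $k$-jet of $\alpha(\gamma)$ at $H(x)$. So $b_\gamma$ is continuous, and it is locally $\beta$-Hölder if $r>k$.

Let $W\subset(X\setminus F)\times V_k$ be the support of $(\mathrm{id},u)_*\lambda$. Its fibers are nonempty and are uniformly bounded over $K_\delta$. By (5.3), $W_{\gamma x}=\gamma W_x+b_\gamma(x)$ for every $x$. Put $\Delta=\sup_{x\in K_\delta}\operatorname{diam}W_x$. Lemma 5.1 gives $\Delta\ge2\Delta$, so $\Delta=0$. Thus $u$ has a continuous version, and $H$ is $C^k$.

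If $r>k$, apply Lemma 5.2 to $w(x,v)=u(x+v)-u(x)$. By (5.3) the error term is $b_\gamma(x+v)-b_\gamma(x)=O(|v|^\beta)$. So $u$, and with it $D^kH$, is locally $\beta$-Hölder. ∎

### 5.4. The analytic case

Suppose $r=\omega$. We already know that $H$ is $C^\infty$. Let $x\notin F$ be rational, with stabilizer $\Gamma_x$. By [CG], an analytic action of a finite-index subgroup of $\mathrm{SL}(n,\mathbb Z)$ is analytically linearizable at a fixed point. So in a suitable analytic chart at $H(x)$ we have $H(x+y)=y+e(y)$, where $e(y)=O(|y|^2)$ and $e\circ\gamma=\gamma\circ e$ as germs for every $\gamma\in\Gamma_x$.

No $V_k$ with $k\ge2$ has a nonzero invariant vector, so $e$ vanishes to infinite order at $0$. Choose a hyperbolic $a\in\Gamma_x$ whose stable space $W$ is a hyperplane. For small $y\in W$ we have $e(y)=a^{-j}e(a^jy)\to0$. So $e$ vanishes on $W$ near $0$.

The space $W$ contains no nonzero integer vector, so it is a graph over the first $n-1$ standard coordinates. For some $m\ge1$, the group $\Gamma_x$ contains the maps $y_n\mapsto y_n+my_1$ and $y_n\mapsto y_n+my_2$. Let $y\in W$ be small, with $y_1/y_2$ irrational. Applying these two maps and their inverses, without leaving a fixed small neighborhood of $0$, we reach a dense subset of a segment of fixed length through $y$ in the $n$th direction. Hence $e=0$ near $0$.

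The set where $H$ is analytic is thus open, invariant, and contains every rational point outside $F$. Irrational points have dense orbits by (Q3), so this set is all of $X\setminus F$.

### 5.5. End of the proof

If $L=X/\pm I$, enlarge $F$ so that it is symmetric and contains the $2$-torsion points. In either case $H$ descends to an equivariant $C^r$ local diffeomorphism $L\setminus F\to M$, which is injective on a set of full measure.

Suppose two distinct points had the same image. Then two disjoint open sets would be mapped diffeomorphically onto the same set, which contradicts injectivity almost everywhere. So $H$ is a diffeomorphism onto its image. Theorem B is proved. ∎

## 6. The torus: proof of Theorem A

### 6.1. The semiconjugacy

The proof of the next lemma is the suspension argument of [BRHW]. We shall apply it to functions modulo constants, which removes the lifting hypothesis of that paper.

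**Lemma 6.1.** *Let a finite-index subgroup $\Gamma<\mathrm{SL}(n,\mathbb Z)$ act by linear isometries on a separable Banach space $\mathcal B$. Every affine action of $\Gamma$ on $E\otimes\mathcal B$ whose linear part is the tensor product action has a fixed point.*

*Proof.* Write $\gamma*w$ for the affine action. Give $E\otimes\mathcal B=\mathcal B^n$ the maximum norm, and let $G=\mathrm{SL}(n,\mathbb R)$ act on the factor $E$. Let $\mathcal M$ be the set of measurable maps $s:G\to\mathcal B^n$, modulo null sets, such that $s(g\gamma^{-1})=\gamma*s(g)$. Left translations preserve $\mathcal M$. For $s,s'\in\mathcal M$, the norm of each component of $g(s(g)-s'(g))$ is a function on $G/\Gamma$.

Let $a=\operatorname{diag}(a_i)\in G$, with all $a_i$ positive and different from $1$. We claim that $\mathcal M$ has exactly one $a$-invariant element.

If $s$ and $s'$ are both invariant, the norm of the $i$th component of $g(s(g)-s'(g))$ is multiplied by $a_i$ under $g\mapsto ag$. By Poincaré recurrence it vanishes. This proves uniqueness.

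For existence, take a fundamental domain $\mathcal D$ contained in finitely many translates of a Siegel set, so that $\log\|g\|$ is integrable on $\mathcal D$. Define $s_0(g\gamma^{-1})=\gamma*0$ for $g\in\mathcal D$, and put $e(g)=g(s_0(ag)-s_0(g))$. The norm of $\gamma*0$ grows at most exponentially in the word length of $\gamma$. By [LMR], that length is $O(1+\log\|\gamma\|)$. So $\log^+\|e\|$ is integrable on $G/\Gamma$, and the series
$$u_i(g)=\sum_{j\ge0}a_i^{-j}e_i(a^jg)\quad(a_i>1),\qquad u_i(g)=-\sum_{j<0}a_i^{-j}e_i(a^jg)\quad(a_i<1)$$
converge almost everywhere. They solve $u(g)=e(g)+a^{-1}u(ag)$. So $s(g)=s_0(g)+g^{-1}u(g)$ is an $a$-invariant element of $\mathcal M$.

By uniqueness, $s$ is invariant under the centralizer of $a$. In particular it does not depend on $a$. Since $n\ge3$, every elementary matrix commutes with some admissible $a$. So $s$ is $G$-invariant, hence essentially constant, and its value is a fixed point. ∎

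**Corollary 6.2.** *An affine action of such a group $\Gamma$ on $X$ with standard linear part has a finite orbit.*

*Proof.* This is well known. The translation parts of such actions form the compact Lie group $Z^1(\Gamma,X)$, whose Lie algebra is $Z^1(\Gamma,E)$. Lemma 6.1 with $\mathcal B=\mathbb R$ gives $H^1(\Gamma,E)=0$. So the coboundaries have finite index, say $k$, in $Z^1(\Gamma,X)$. After a change of origin, the translation part therefore takes values in the $k$-torsion points. The orbit of the new origin is finite. ∎

Let $\alpha$ be as in Theorem A. Consider the continuous maps $\tilde h:E\to E$ that commute with integer translations, taken modulo additive constants. They form an affine space over $E\otimes\mathcal B$, where $\mathcal B=C(\mathbb T^n)/\mathbb R$. Put
$$\gamma*\tilde h=\gamma\circ\tilde h\circ\widetilde{\alpha(\gamma)}^{\,-1}.$$
A different lift of $\alpha(\gamma)$ changes the right side by a constant. So this is a well-defined affine action.

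Lemma 6.1 gives a fixed point. It descends to a map $h$ homotopic to the identity, with $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$, where $\rho(\gamma)$ is affine with linear part $\gamma$. Since $h$ is onto, $\rho$ is an action. This proves part (1).

By Corollary 6.2, after translating $h$ we may assume that $\rho$ is linear on a finite-index subgroup $\Gamma_0$. Fix a Cartan subgroup $C<\Gamma_0$, and use its eigencoordinates on $E$.

### 6.2. The fibers

The next lemma is a version of the nested cube argument of [KRH07].

**Lemma 6.3.** *Consider a family of hyperplanes $\{y_i=c\}$ that includes almost every $c$ for each $i$. Let $\Phi$ be a map from their union to $\mathbb T^n$, continuous on each hyperplane, with $h\circ\Phi=q$. Let $\tilde\Phi$ be its lift with $\tilde h\circ\tilde\Phi=\mathrm{id}$. If $Q$ is a cube centered at $x$ whose faces lie in these hyperplanes, then $\tilde h^{-1}(x)$ lies in the convex hull of $\tilde\Phi(\partial Q)$.*

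*Proof.* The lift $\tilde\Phi$ is continuous on each hyperplane. Both $\tilde h$ and $\tilde\Phi$ move points by at most some constant $D$. Let $\tilde h(p)=x$. For a box $R$ bounded by hyperplanes of the family that avoid $x$, let $w(R)$ be the winding number of $\tilde\Phi|_{\partial R}$ about $p$.

If $R$ is a very large cube centered at $x$, then $w(R)=1$. The hyperplanes bounding $Q$ cut this cube into $3^n$ boxes, and $w$ is additive.

Let $R'\ne Q$ be one of these boxes. For some $i$, the function $y_i-x_i$ has constant sign on $R'$ and is bounded away from $0$. Choose $a\in C$ that expands the $i$th coordinate very strongly, and a lift $f$ of $\alpha(a)$ with $\tilde h\circ f=a\circ\tilde h$. Then $f\tilde\Phi(\partial R')$ lies within $D$ of $aR'$, and $f(p)$ lies within $D$ of $ax$. So a hyperplane separates them. As $f$ is a homeomorphism of $E$, it follows that $w(R')=0$.

Hence $w(Q)=1$, which forces $p$ into the convex hull. ∎

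Since $C$ is amenable and $h$ is onto, there is an ergodic $C$-invariant measure projecting to $\lambda$. Apply Proposition 3.1 with $h_0=h$. By continuity, $h\circ\Phi=q$ holds everywhere on almost every good hyperplane. For almost every $x$, the set $\tilde\Phi(\partial Q_t)$ is a connected lift of a set of diameter $O(t)$, so it too has diameter $O(t)$. By Lemma 6.3, almost every fiber of $h$ is a single point.

There is therefore exactly one probability $\mu$ with $h_*\mu=\lambda$. It is $\Gamma$-invariant, and $h$ is a measurable isomorphism from $\mu$ to $\lambda$. Theorem B for $\Gamma_0$ gives a finite set $F$ and an open $C^r$ embedding $H:X\setminus F\to\mathbb T^n$ with $h\circ H=\mathrm{id}$. Replace $F$ by the finite set $\rho(\Gamma)F$.

Only countably many coordinate hyperplanes meet $q^{-1}F$. Apply Lemma 6.3 to $\Phi=H\circ q$ on the others. Since $H$ is continuous, we get $h^{-1}(x)=\{H(x)\}$ for *every* $x\notin F$. This proves part (2).

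Finally, let $B$ be a small closed ball about $x\in F$. The compact set $h^{-1}(B)$ contains the connected set $H(\partial B)$, and its boundary lies in $H(\partial B)$. Each of its components meets its boundary, so $h^{-1}(B)$ is connected. The fiber $h^{-1}(x)$ is a nested intersection of such sets, so it is connected. This proves part (3). ∎

**Remark 6.4 (the full group).** If $\Gamma=\mathrm{SL}(n,\mathbb Z)$ and $n\ge4$, one can take $\rho$ linear. Let $b_{ij}$ be the translation part of the elementary matrix $e_{ij}$. Given $l\ne i$, choose $k\notin\{i,j,l\}$. The relation $[e_{ij},e_{kl}]=1$ shows that the $l$th coordinate of $b_{ij}$ vanishes. So $\rho(e_{ij})$ has the form $x_i\mapsto x_i+x_j+t_{ij}$. The relation $[e_{ij},e_{jk}]=e_{ik}$ gives $t_{ik}=t_{jk}=:t_k$. Then $(-t_1,\dots,-t_n)$ is a fixed point.

For $n=3$ an affine model is necessary. The classical fact $H^1(\mathrm{SL}(3,\mathbb F_2),\mathbb F_2^3)\ne0$ gives an affine action of $\mathrm{SL}(3,\mathbb Z)$ on $\mathbb T^3$ with $2$-torsion translation parts that fixes no $2$-torsion point. If $x$ were fixed, then $2x$ would be fixed by the linear action, and so $2x=0$. Hence this action has no fixed point. Part (3) of [KRH10, Theorem 1.1] should therefore be read with an affine model when $n=3$.

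## 7. Positive entropy: proof of Theorem C

Under the hypotheses of Theorem C, [BL, Theorem 1.4] provides a finite-index subgroup $\Gamma_1$ and a $\Gamma_1$-invariant set of positive measure. With respect to the normalized restriction $\mu_1$ of $\mu$ to that set, the action of $\Gamma_1$ is measurably isomorphic to an affine action on $(L,\lambda)$.

By ergodicity, $\mu$ is the average of the finitely many translates of $\mu_1$. So a conjugate of a power of the given element lies in $\Gamma_1$ and has positive entropy for $\mu_1$. Hence the linear part of the affine action has infinite image.

We now pass to finite-index subgroups three times.

1. We arrange that the linear parts lie in the level-$3$ congruence subgroup, up to sign when $L=X/\pm I$. That subgroup does not contain $-I$, so the action lifts to $X$.
2. By Margulis superrigidity [Ma], we arrange that the linear part is the restriction of an automorphism of $\mathrm{SL}(n,\mathbb R)$. It is then an isomorphism onto a lattice contained in $\mathrm{SL}(n,\mathbb Z)$, that is, onto a finite-index subgroup.
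3. We make the action linear. If $L=X$, we use Corollary 6.2 and move the origin. If $L=X/\pm I$, the lifted action commutes with $-I$, so it permutes the $2$-torsion points, and we take the stabilizer of $0$.

Let $\Gamma'$ be a finite-index subgroup of the resulting group that is normal in $\Gamma$. Theorem B applies to $(\Gamma',\mu_1)$ and gives an open set $U_1$ with the required properties. In particular, $\mu_1$ is equivalent to the restriction of volume to $U_1$.

Let $\mu_i=\alpha(\gamma_i)_*\mu_1$, for $1\le i\le m$, be the distinct translates of $\mu_1$, and put $U_i=\alpha(\gamma_i)U_1$. The measures $\mu_i$ are $\Gamma'$-ergodic, hence mutually singular. Each is equivalent to volume on the open set $U_i$, so these sets are disjoint. Since $\mu=\frac1m\sum_i\mu_i$, Theorem C follows. ∎
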